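\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Lg}{\mathcal{L}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title[log-Sobolev with an external field.]{The log-Sobolev inequality for $\varphi^4_2$ and $\varphi^4_3$ with an external field.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the continuum $\varphi^4$ measures in dimensions two and three in a constant external field $h\neq0$. We prove that they satisfy a log-Sobolev inequality, uniformly in the volume and in the lattice spacing, for every coupling and every mass. This includes the low temperature regime, where the inequality fails at $h=0$. Together with the theorem of Bauerschmidt and Dagallier, the result determines all the parameters for which the inequality holds.
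\end{abstract}
\maketitle

\section{Introduction}

Our subject is the logarithmic Sobolev inequality for the Euclidean field theories in dimension $d=2,3$ given formally by
$$\nu(d\varphi)\propto\exp\Big(-\int\Big(\frac12|\nabla\varphi|^2+\frac\lambda4\varphi^4+\frac{\mu-\infty}2\varphi^2-h\varphi\Big)dx\Big)\,d\varphi .$$
The mass $\mu$ plays the role of a temperature, and at $h=0$ there is a phase transition at a critical value $\mu_c(\lambda)$. Our purpose is to show that any field $h\neq0$, however small, gives a log-Sobolev inequality which is uniform in the volume, whatever the values of $\lambda>0$ and $\mu\in\R$.

The inequality for the continuum $\varphi^4$ measures was conjectured in \cite{Z} (see \cite{B-D}). The problem has since been approached in two ways.

The first works with the stochastic quantisation equation. It gives exponential ergodicity in a fixed volume (\cite{T-W}, \cite{H-S}), and in infinite volume at weak coupling (\cite{D-H-Y-Z}).

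The second works with the Polchinski equation. It was introduced for the sine-Gordon model in \cite{B-B2}, and recent applications are \cite{Ra} and \cite{A-B-B-D}. Combining it with the correlation inequality of \cite{D-S-S}, Bauerschmidt and Dagallier \cite{B-D} proved that at $h=0$ the $\varphi^4_2$ and $\varphi^4_3$ measures satisfy a uniform log-Sobolev inequality exactly when the susceptibility is bounded. Consequences for the dynamics are drawn in \cite{B-D-W}. Their proof tolerates an external field, but it bounds every covariance by its value at zero field. Thus it gives no uniform constant for $\mu<\mu_c$, where the zero field susceptibility diverges. For the decay of the spectral gap at $h=0$ and low temperature see \cite{C-G-W}. As far as we know, for $\mu<\mu_c$ and small $h\ne0$ even a uniform spectral gap was open, in both dimensions.

On the lattice the usual route to the inequality goes through mixing conditions which are uniform in the boundary conditions (\cite{S-Z}). The Ising model in a field is weakly mixing (\cite{M-O}, \cite{S-S}, \cite{O}), and in the plane this implies strong mixing on squares (\cite{M-O-S}). In three dimensions that implication is not available, because of possible transitions along the boundary. In the continuum there is the further difficulty that boundary conditions are unbounded distributions.

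We follow instead the idea of Papageorgiou \cite{Pa}. He perturbs a measure which satisfies the log-Sobolev inequality by a quadratic interaction, and he does not ask for uniformity in the boundary conditions. The sweeping out inequalities are allowed to carry unbounded local weights. These are then absorbed, in the mean, by a U-bound inequality of the kind introduced in \cite{H-Z}. In our case the good measure is the $\varphi^4$ measure with a large mass, and the quadratic interaction is the term which lowers the mass to $\mu$.

In \cite{Pa} the interaction is small. Ours is not, and two further arguments are needed. We obtain the contraction in the sweeping out inequality from the external field, by comparing a volume term with a surface term in the free energy. We then apply this inequality, in $L^1$, to the gradient of an extremal function of the log-Sobolev inequality, and it is for this gradient that we prove the U-bound.

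\section{General framework and main result.}

Let $d\in\{2,3\}$, let $L\ge1$ be an integer, and let $\epsilon=2^{-N}$ with $N\ge2$ an integer. On the torus $\Lambda=(\epsilon\Z/L\Z)^d$ we write $\int f=\epsilon^d\sum_xf(x)$. Volumes $|A|$, kernels, convolutions and the norms $\|\cdot\|_q$ refer to this integral. We denote by $|x|$ the sup-distance from $x$ to $0$, and we put
$$B_r(x)=\{y:|y-x|\le r\},\qquad B_r=B_r(0),\qquad Q=[0,1)^d\cap\Lambda .$$
The configuration space is $\Hs=L^2(\Lambda)$, with scalar product $\langle\cdot,\cdot\rangle$, norm $\|\cdot\|$ and the pointwise order. Its gradient $\nabla$ has components $\nabla_xF=\epsilon^{-d}\partial F/\partial\varphi(x)$. We write $\gamma$ for its standard Gaussian measure.

Fix $\lambda>0$. For a mass $\mu\in\R$ and a field $f\in\Hs$ define
$$\nu_{\mu,f}(d\varphi)=\frac1{Z(\mu,f)}\exp\Big(-\int\Big(\frac12\varphi(-\Delta^\epsilon\varphi)+\frac\lambda4\varphi^4+\frac{\mu+c_\epsilon}2\varphi^2-f\varphi\Big)\Big)\,d\varphi .$$
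Here $\Delta^\epsilon$ is the lattice Laplacian. The counterterm is the one of \cite{B-D},
$$c_\epsilon=-3\lambda\, \Gamma(0)+6\lambda^2\|\Gamma\|_3^3,\qquad \Gamma=(1-\Delta^\epsilon)^{-1}(0,\cdot).$$
A probability measure $\nu$ on $\Hs$ satisfies the log-Sobolev inequality with constant $c$ if
\begin{equation}\label{LS}
\Ent_\nu(F^2):=\nu\Big(F^2\log\frac{F^2}{\nu F^2}\Big)\le c\,\nu\|\nabla F\|^2
\end{equation}
for all smooth bounded $F$. Our main result is the following.

\begin{thm}\label{theorem}
Let $d\in\{2,3\}$, $\lambda>0$, $\mu\in\R$, and let $h\neq0$ be a constant. Then $\nu_{\mu,h}$ satisfies the log-Sobolev inequality (\ref{LS}) with a constant $c=c(d,\lambda,\mu,h)$ which depends neither on $\epsilon$ nor on $L$.
\end{thm}

By this theorem and \cite[Theorem 1.1]{B-D}, the inequality holds uniformly in $\epsilon$ and $L$ if and only if either $h\neq0$, or $h=0$ and the susceptibility is bounded. To pass to the limit, we regard $\varphi$ as a periodic distribution on $\R^d$, with $\varphi(f)=\epsilon^d\sum_{x\in\epsilon\Z^d}\varphi(x)f(x)$.

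\begin{cor}\label{corollary}
For $h\ne0$ the measures $\nu_{\mu,h}$ are tight on $\mathcal S'(\R^d)$. Every limit point as $\epsilon\to0$ and $L\to\infty$ satisfies (\ref{LS}), with the gradient of $L^2(\R^d)$, for all $F=F_0(\varphi(f_1),\dots,\varphi(f_n))$ with $F_0\in C_b^\infty(\R^n)$ and $f_i\in C_c^\infty(\R^d)$.
\end{cor}

By symmetry we assume $h>0$. From now on $C$ denotes constants which depend only on $d,\lambda,\mu,h$.

We list what we use about the model. For any mass $\mu'$, let $M_{\mu',f}(x)$ be the mean and $G_{\mu',f}(x,y)$ the covariance of $\varphi$ under $\nu_{\mu',f}$. Put $S_{\mu'}=G_{\mu',0}(0,\cdot)$ and $\chi_{\mu'}=\int S_{\mu'}$.

\smallskip
\noindent(K1) The FKG and Griffiths inequalities hold (\cite{G-J}). The Lebowitz inequality \cite{L} gives $-\partial_{\mu'}S_{\mu'}\le S_{\mu'}*S_{\mu'}$. The infrared bound \cite{F-S-S} gives $0\le\widehat S_{\mu'}(q)\le C|q|^{-2}$ for all momenta $q\neq0$ in $(-\pi/\epsilon,\pi/\epsilon]^d$.

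\smallskip
\noindent(K2) For every $f\in\Hs$ and every $g\ge0$,
$$M_{\mu',f+g}-M_{\mu',f-g}\le2M_{\mu',g},\qquad 0\le G_{\mu',f}(x,y)\le S_{\mu'}(x-y).$$
The upper bounds are Theorem 1.1 and Corollary 1.3 of \cite{D-S-S}. They pass from the Ising model to $\varphi^4$ by the approximation of \cite{S-G}.

\smallskip
\noindent(K3) There are $s_0>0$ and an integrable function $p\ge0$ on $[s_0,\infty)$, both independent of $\epsilon$ and $L$, such that $\chi_{\mu+s}\le s^{-1}+p(s)$ for $s\ge s_0$ (\cite[Proposition 4.1]{B-D}). Consequently, for $s\ge s_0$ and every $f\in\Hs$, the measure $\nu_{\mu+s,f}$ satisfies (\ref{LS}) with $c=2s^{-1}\exp(2\int_s^\infty p)$. This is the criterion of \cite[Section 2]{B-D}. It is stated there for $f=0$. Its proof bounds the Hessian of the renormalised potential at every point, and the field $f$ only translates that point.

\smallskip
\noindent(K4) For every $\mu'\in\R$ we have $\sup_{\epsilon,L}\nu_{\mu',0}\big((\int_Q\varphi)^2\big)<\infty$. This is contained in the moment bounds which give tightness of the lattice measures; see \cite{G-H} for $d=3$ and \cite{S-Z-Z} for $d=2$. By the Griffiths inequalities one may replace $1_Q$ by a smooth majorant, and a bounded change of the counterterm is immaterial.

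\smallskip
Most of the work concerns a smoothed version of $\nu_{\mu,h}$, as in \cite{B-B1} and \cite{C-E}. Let $\kappa\ge s_0$ be the constant of Lemma \ref{lemk} below, and set
$$\Psi(z)=\log\nu_{\mu+\kappa,0}\big(e^{\sqrt\kappa\langle z,\varphi\rangle}\big),\qquad m=\nabla\Psi,\qquad \Pi_f(dz)\propto e^{-\frac12\|z-f\|^2+\Psi(z)}dz .$$
If $\varphi\sim\nu_{\mu,\sqrt\kappa f}$ and $W\sim\gamma$ are independent, then
\begin{equation}\label{smooth}
z=f+\sqrt\kappa\,\varphi+W\ \text{ has law }\Pi_f,\quad\text{and given $z$ the law of $\varphi$ is }\ \nu^z:=\nu_{\mu+\kappa,\sqrt\kappa z}.
\end{equation}
This is seen by expanding the square in the joint density. Put $b=h/\sqrt\kappa$ and write $\Pi=\Pi_b=e^{-U}dz$. The semigroup $P_t$ generated by
$$\Lg=\operatorname{tr}\nabla^2+\langle b-z+m(z),\nabla\rangle$$
is reversible for $\Pi$. It commutes with the translations $(\tau_xz)(y)=z(x+y)$.

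The weights are measured as follows. Let $a=10^{-3}$ and
$$\|v\|_{(x)}^2=\int e^{-2a|y-x|}v(y)^2dy .$$
For $V:\Hs\to\R$ we write $\Lip(V)$ for the Lipschitz constant with respect to $\|\cdot\|_{(0)}$, and we define
$$[F]=\inf\{\Lip(V)+\Pi V:\ V\ge|F|\}.$$

Let $0<\alpha\le\frac14$. Consider a probability measure $\rho=e^{2\ell}\Pi$ with $\ell$ smooth and $\rho\|z\|^2<\infty$, and put
$$X=\nabla\ell,\qquad A_1=\rho\|X\|_1,\qquad A_2=\rho\|X\|^2 .$$
We call $\rho$ an \emph{$\alpha$-extremal} if
\begin{equation}\label{extremal}
\Lg\ell+\|X\|^2+\alpha\ell\ \text{ is constant}\qquad\text{and}\qquad 2A_2<\alpha\Ent_\Pi(e^{2\ell})<\infty .
\end{equation}
Such a measure exists whenever $\Pi$ fails (\ref{LS}) with $c=2/\alpha$ (Lemma \ref{lemext}). We write $|X|$ for the function $x\mapsto|X(x)|$.

Theorem \ref{theorem} rests on two propositions. The first reduces the log-Sobolev inequality for $\Pi$ to a U-bound inequality.

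\begin{prop}\label{proposition}
Assume that for all $\alpha\le\frac14$ every $\alpha$-extremal satisfies the U-bound inequality
\begin{equation}\label{Ubound}
\pi(F):=\rho\Big(\int|X(x)|\,F(\tau_xz)\,dx\Big)\le C\,[F]\,(A_1+A_2)
\end{equation}
for all measurable $F\ge0$. Then $\Pi$ satisfies the log-Sobolev inequality with a constant independent of $\epsilon$ and $L$.
\end{prop}

The second says that this assumption always holds.

\begin{prop}\label{propUbound}
For $\alpha\le\frac14$ every $\alpha$-extremal satisfies the U-bound inequality (\ref{Ubound}).
\end{prop}

The paper is arranged as follows. In section \ref{secsmooth} we turn (K1)--(K4) into bounds on $m$ which are uniform in $\epsilon$. Proposition \ref{propUbound} is proved in section \ref{secU}. Sections \ref{secfirst} and \ref{secsecond} contain two sweeping out inequalities, one for $P_t$ and one for its gradient. The hypothesis $h\ne0$ enters only through Lemma \ref{lemw}. In section \ref{secfinal} we prove Proposition \ref{proposition} and deduce the theorem and its corollary.

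\section{The smoothed measure.}\label{secsmooth}

We begin with a form of the GHS inequality. It is a standard consequence of the duplicate variables of \cite{L} and \cite{E-M}, and we include the proof.

\begin{lem}\label{lemGHS}
If $f,g\ge0$, then $G_{\mu',f+g}(x,y)\le G_{\mu',f-g}(x,y)$ for all $x,y$.
\end{lem}

\begin{proof}
Take four independent fields, $\varphi_1,\varphi_3$ with external field $f+g$ and $\varphi_2,\varphi_4$ with external field $f-g$. Make the orthogonal change of variables
\begin{align*}
2\varphi_1&=\xi_0+\xi_1+\xi_2-\xi_3,& 2\varphi_2&=\xi_0-\xi_1+\xi_2+\xi_3,\\
2\varphi_3&=\xi_0+\xi_1-\xi_2+\xi_3,& 2\varphi_4&=\xi_0-\xi_1-\xi_2-\xi_3 .
\end{align*}
The nearest neighbour terms keep their form, and the linear terms become $2f\xi_0+2g\xi_1$. The sum $\sum_i\varphi_i^4$ equals $-6\xi_0\xi_1\xi_2\xi_3$ plus a polynomial which is even in each variable. So the joint density is a function which is even in each $\xi_i(x)$, times the exponential of a polynomial with nonnegative coefficients. Expanding the exponential, we see that every monomial has nonnegative expectation. Since $\varphi_1-\varphi_3=\xi_2-\xi_3$ and $\varphi_2-\varphi_4=\xi_2+\xi_3$,
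$$G_{\mu',f-g}(x,y)-G_{\mu',f+g}(x,y)=\E\big(\xi_2(x)\xi_3(y)+\xi_3(x)\xi_2(y)\big)\ge0 .$$
\end{proof}

The next lemma fixes $\kappa$.

\begin{lem}\label{lemk}
There is $\kappa\ge s_0$, independent of $\epsilon$ and $L$, such that $k:=\kappa S_{\mu+\kappa}$ satisfies
$$\int k\le\frac{65}{64},\qquad\int k(x)\,(e^{a|x|}-1)\,dx\le\frac1{64},\qquad\int k(x)^2e^{2a|x|}dx\le C .$$
\end{lem}

\begin{proof}
Take coordinates in $(-L/2,L/2]$ and put $D(s)=\int S_{\mu+s}(x)(\cosh x_1-1)\,dx$. Reduction modulo $L$ does not increase $\cosh$, and $S=S_{\mu+s}$ is even in $x_1$. Hence $\int(S*S)\cosh x_1\le(\int S\cosh x_1)^2$, and (K1) gives $-D'\le D(2\chi_{\mu+s}+D)$. By (K3), the function $y(s)=s^2D(s)$ satisfies
$$-y'\le y\,\big(2p(s)+y/s^2\big).$$
For fixed $\epsilon,L$ and large $s$, the Griffiths inequality gives $S_{\mu+s}\le(-\Delta^\epsilon+\mu+c_\epsilon+s)^{-1}(0,\cdot)$. Expanding this resolvent we get $\limsup_{s\to\infty}y(s)\le2\epsilon^{-2}(\cosh\epsilon-1)\le2$.

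As $p$ is integrable, we can choose $\kappa\ge\max(s_0,8)$ with $\kappa p(\kappa)\le\frac1{64}$ and $2\int_\kappa^\infty p+4/\kappa<\log2$. Integrating the differential inequality down from $s=\infty$, we find that $y$ cannot reach $4$ on $[\kappa,\infty)$. Thus $\int k\le\frac{65}{64}$ and $\int k\cosh x_j\le2$ for each $j$, so that $\int ke^{|x|}\le12$. The second bound follows from $e^{a|x|}-1\le ae^{|x|}$.

Finally, $0\le\widehat k(q)\le C(1+|q|^2)^{-1}$ by (K1). Since $\frac{10}3>d$, the Hausdorff--Young inequality gives $\|k\|_{5/2}\le C$. By H\"older's inequality,
$$\int k^2e^{2a|x|}\le\Big(\int ke^{6a|x|}\Big)^{1/3}\Big(\int k^{5/2}\Big)^{2/3}\le C .$$
\end{proof}

Note that $\|v\|_{(x)}\le e^{a|x-y|}\|v\|_{(y)}$. Hence convolution with a kernel $j\ge0$ has norm at most $\int je^{a|x|}$ for each of the norms $\|\cdot\|_{(x)}$ and $\|\cdot\|_q$. For $j=k$ this is at most $\frac{33}{32}$.

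\begin{lem}\label{lemm}
The map $m$ is odd and has the following properties, for all $z,v,v',u\in\Hs$.
\begin{enumerate}
\item[(a)] The kernel of $\nabla m=\nabla^2\Psi$ satisfies $0\le\nabla m(z)(x,y)\le k(x-y)$. As quadratic forms, $0\le\nabla m\le\frac{33}{32}$.
\item[(b)] There are $K>0$, independent of $\epsilon$ and $L$, and a kernel $k'\ge0$ with $\int k'e^{a|x|}\le\frac14$, such that pointwise
$$|m(z+v)-m(z)|\le K+k'*|v| .$$
\item[(c)] $|\nabla^3\Psi(z)(u,v,v')|\le C\|u\|_\infty\|v\|\,\|v'\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $\mu_1=\mu+\kappa$. Then $\nabla m(z)=\kappa G_{\mu_1,\sqrt\kappa z}$, and (K2) applies.

(b) We first show that a large constant field makes the susceptibility small. By (K3) we can fix $s>0$ with $\kappa\chi_{\mu_1+s}\le\frac1{32}$. Write $S=S_{\mu_1+s}$. We claim that
\begin{equation}\label{wick}
S_{\mu_1-s}(0)-S(0)\le C .
\end{equation}
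Let $\varphi\sim\nu_{\mu_1-s,0}$ and $y=\sqrt{2s}\,\varphi+W$, with $W\sim\gamma$ independent. Given $y$, the law of $\varphi$ is $\nu_{\mu_1+s,\sqrt{2s}\,y}$. By (K2) the conditional variance of $\varphi(0)$ is at most $S(0)$. So the left hand side of (\ref{wick}) is at most $\Var n$, where $n(y)=\E(\varphi(0)\mid y)$.

Put $n_1(y)=\sqrt{2s}\,(S*y)(0)$. By (K2) both $n_1+n$ and $n_1-n$ are increasing. As in \cite{N}, the FKG inequality for these two functions gives
$$\Var n\le\Var n_1=2s\|S\|^2+4s^2L^{-d}\sum_q\widehat S(q)^2\,\widehat S_{\mu_1-s}(q).$$
The term $\|S\|^2$ and the part of the sum with $|q|\ge1$ are bounded by (K1). For $|q|<1$ we have $\widehat S(q)^2\le C|\widehat{1_Q}(q)|^2$, so the remaining part is bounded by (K4). This proves (\ref{wick}).

Let $H>0$ be constant. The function $\log Z$ is jointly convex in the mass and the field. Using this, then (K2), and then convexity in the mass, we get
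\begin{align*}
\log\frac{Z(\mu_1,H)}{Z(\mu_1,0)}&\le\frac12\log\frac{Z(\mu_1+s,2H)}{Z(\mu_1+s,0)}+\frac12\log\frac{Z(\mu_1+s,0)\,Z(\mu_1-s,0)}{Z(\mu_1,0)^2}\\
&\le L^d\Big(H^2\chi_{\mu_1+s}+\frac s4\big(S_{\mu_1-s}(0)-S(0)\big)\Big).
\end{align*}
By Lemma \ref{lemGHS} the covariance decreases as a nonnegative field increases. So the left hand side is at least $\frac12L^dH^2\int G_{\mu_1,H}(0,\cdot)$. With (\ref{wick}) we obtain
$$\kappa\int G_{\mu_1,H}(0,\cdot)\le\frac1{16}+\frac C{H^2}.$$
Hence there is a constant $H_0$, independent of $\epsilon$ and $L$, for which $k'=\nabla m(H_0)(0,\cdot)$ has $\int k'\le\frac18$. Since $k'\le k$, Lemma \ref{lemk} gives $\int k'e^{a|x|}\le\frac14$.

Now monotonicity, (K2) and Lemma \ref{lemGHS} give
$$m(z+v)-m(z)\le m(z+|v|)-m(z)\le2m(|v|/2)\le2m(H_0+|v|/2)\le2m(H_0)+k'*|v| .$$
By (a), $2m(H_0)\le K:=4H_0$. Exchanging $z$ and $z+v$ gives the other half of (b).

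(c) By (a), the variables $\sqrt\kappa\langle e,\varphi\rangle$ with $\|e\|=1$ are uniformly subgaussian about their means under all the measures $\nu^z$. So for each $n\ge2$ the multilinear form $\nabla^n\Psi(z)$ has norm bounded by a constant depending only on $n$.

Let $e_1,e_2,e_3$ be unit vectors supported in cubes $Q+y_1,Q+y_2,Q+y_3$, where the $y_i$ have integer coordinates. The function $\eta(t)=\nabla^2\Psi(z+te_3)(e_1,e_2)$ satisfies $|\eta|\le Ce^{-a|y_1-y_2|}$ and $|\eta''|\le C$ on $\R$. Landau's inequality $\|\eta'\|_\infty^2\le4\|\eta\|_\infty\|\eta''\|_\infty$ and symmetry give
$$|\nabla^3\Psi(z)(e_1,e_2,e_3)|\le C\exp\Big(-\frac a2\max_{i,j}|y_i-y_j|\Big).$$
Decompose $u,v,v'$ along the unit cubes, sum over $y_1$, and use Young's inequality in $y_2,y_3$.
\end{proof}

Let $W_t$ be a standard Brownian motion in $\Hs$, and let $\Phi^f_t(z)$ be the solution, started at $z$, of
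\begin{equation}\label{sde}
dz_t=(f-z_t+m(z_t))\,dt+\sqrt2\,dW_t .
\end{equation}
We write $\Phi_t=\Phi_t^b$, so that $P_tF(z)=\E F(\Phi_t(z))$, and $\Phi_{s,t}$ for the same flow between the times $s$ and $t$. We denote by $\Pi_f^{A,\omega}$ the measure $\Pi_f$ conditioned on $z=\omega$ outside $A$. Below, $k$ and $k'$ also stand for the convolution operators.

\begin{lem}\label{lemflow}
\begin{enumerate}
\item[(a)] $\Phi_t^f(z)$ is increasing in $z$ and in $f$, and $0\le D\Phi_t\le e^{t(k-1)}$ entrywise.
\item[(b)] $|\Phi_t(z)-\Phi_t(z')|\le2K+e^{t(k'-1)}|z-z'|$. If $|z-z'|\le2K$, then $|\Phi_t(z)-\Phi_t(z')|\le2K$.
\item[(c)] If $f\ge f'$, there is a coupling $(z,z')$ of $\Pi_f^{A,\omega}$ and $\Pi_{f'}^{A,\omega}$ such that on $A$
$$f-f'\le z-z'\le2K+2\|f-f'\|_\infty .$$
\item[(d)] $\Pi(V-\gamma V)^2\le C\Lip(V)^2$ for every Lipschitz function $V$.
\end{enumerate}
\end{lem}

\begin{proof}
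Let $v_t$ be the difference of two solutions with the same noise and fields $f,f'$. Then $\partial_tv=f-f'-v+N_tv$, where $N_t$ is a kernel with $0\le N_t\le k$. This gives (a). By Lemma \ref{lemm}(b), $\partial_t|v|\le|f-f'|+K-|v|+k'*|v|$. Therefore
$$|v_t|\le e^{t(k'-1)}|v_0|+\tfrac43\big(K+\|f-f'\|_\infty\big)(1-e^{-3t/4}),$$
which gives (b).

For (c), run (\ref{sde}) in $A$ only, with $z=\omega$ outside $A$, and start both solutions at the same point. The last bound still holds, and $v_t\ge(1-e^{-t})(f-f')$ on $A$. Both diffusions are finite dimensional and ergodic, so any limit point of the joint law as $t\to\infty$ is a coupling as required.

For (d), let $y_t$ be the stationary solution of $dy_t=-y_tdt+\sqrt2\,dW_t$, which has law $\gamma$. The difference $v_t=\Phi_t(y_0)-y_t$ satisfies
$$|v_t|\le\int_0^te^{(t-s)(k'-1)}\big(b+K+|m(y_s)|\big)\,ds .$$
Since $m$ is odd, the Gaussian Poincar\'e inequality gives
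\begin{equation}\label{mgauss}
\gamma\big(m(\cdot)(x)^2\big)\le\|k\|^2\le C\qquad\text{for all }x .
\end{equation}
Hence $\E\|v_t\|_{(0)}^2\le C$. Also $\|\nabla V\|\le\Lip(V)$, so $\gamma(V-\gamma V)^2\le\Lip(V)^2$. Thus $\E(V(y_t+v_t)-\gamma V)^2\le C\Lip(V)^2$, and we let $t\to\infty$.
\end{proof}

We record some properties of $[\,\cdot\,]$. It is monotone in $|F|$ and subadditive, and $[1]=1$. By the Arzel\`a--Ascoli theorem and Fatou's lemma it is lower semicontinuous under pointwise convergence. So subadditivity extends to integrals of continuous families. From Lemma \ref{lemflow}(a) and (d),
\begin{equation}\label{bracket}
[P_sF]\le e^{s/32}[F],\qquad[F\circ\tau_y]\le e^{a|y|}[F],\qquad[V-\Pi V]\le C\Lip(V).
\end{equation}
Moreover, if $z\sim\Pi$ and $v$ is any random field with $\|v\|_\infty\le C$, then
\begin{equation}\label{L2}
\E F(z+v)^2\le C[F]^2 .
\end{equation}

\section{Proof of the U-bound inequality.}\label{secU}

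Let $\rho$ be an $\alpha$-extremal. The following lemma is an $L^1$ substitute for the Bochner formula.

\begin{lem}\label{lemKato}
Let $Y:\Hs\to\Hs$ be $C^2$, with $Y\ge0$, with bounded first derivative, and with $\Lg Y$ of at most linear growth. Then
\begin{equation}\label{Kato}
\rho\big\langle|X|,(1-\alpha-\nabla m-\Lg)Y\big\rangle\le2\rho\big\langle|X|,(DY)X\big\rangle .
\end{equation}
\end{lem}

\begin{proof}
The operator $\Lg_\rho=\Lg+2\langle X,\nabla\rangle$ is symmetric for $\rho$. Differentiating (\ref{extremal}) gives $\Lg_\rho X=(1-\alpha-\nabla m)X$. The kernel $\nabla m$ is nonnegative, so Kato's inequality gives
$$\Lg_\rho|X|\ge(1-\alpha-\nabla m)|X|$$
componentwise, in the sense of distributions. We test this against $\zeta(z/R)Y$, where $\zeta\ge0$ is smooth, equal to $1$ for $\|z\|\le1$ and to $0$ for $\|z\|\ge2$. Up to a factor independent of $R\ge1$, the terms containing derivatives of $\zeta$ are bounded by
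$$\rho\big(\|X\|(\|z\|+\|X\|)1_{\{\|z\|\ge R\}}\big).$$
They vanish as $R\to\infty$. Since $\nabla m$ is symmetric, (\ref{Kato}) follows.
\end{proof}

\subsection{Proof of Proposition \ref{propUbound}.}
The measure $\pi$ in (\ref{Ubound}) has total mass $A_1$. Let
$$\mathcal D=\sup\{\pi(V):\ V\ge0,\ \Lip(V)\le1,\ \gamma V\le1\}.$$
It is finite, because $\Hs$ is finite dimensional and $\rho(\|X\|(1+\|z\|))<\infty$. Any Lipschitz $V\ge0$ satisfies $V\le\gamma V+|V-\gamma V|$ and $\gamma|V-\gamma V|\le\Lip(V)$. Hence
\begin{equation}\label{piV}
\pi(V)\le A_1\gamma V+\mathcal D\Lip(V).
\end{equation}
By Lemma \ref{lemflow}(d), $\gamma V\le\Pi V+C\Lip(V)$. So it suffices to prove $\mathcal D\le C(A_1+A_2)$.

Let $V$ be as in the definition of $\mathcal D$. Let $\Lg_0=\operatorname{tr}\nabla^2-\langle z,\nabla\rangle$, and put $Y_0=(1-\alpha-\Lg_0)^{-1}V$. This function is $C^2$ by elliptic regularity. By Mehler's formula,
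$$Y_0\ge0,\qquad\gamma Y_0\le\frac43,\qquad\Lip(Y_0)\le\frac1{2-\alpha}\le\frac47 .$$
We apply (\ref{Kato}) to $Y(z)(x)=Y_0(\tau_xz)$. Its right hand side is at most
$$2\rho\int|X(x)|\,\|X\|_{(x)}dx\le CA_2$$
by the Cauchy--Schwarz inequality. Since $\Lg-\Lg_0=\langle b+m,\nabla\rangle$, we obtain
\begin{equation}\label{Ustep}
\pi(V)\le\pi(Y_1)+\frac47\,\pi\big(\|b+m\|_{(0)}\big)+CA_2,\qquad Y_1:=\int k(y)\,Y_0\circ\tau_y\,dy .
\end{equation}
Here $\Lip(Y_1)\le\frac{33}{32}\cdot\frac47$ and $\gamma Y_1\le2$. For the second term define
$$V_1(z)=\inf_{z'}\Big(\|m(z')\|_{(0)}+\frac14\|z-z'\|_{(0)}\Big).$$
Then $\Lip(V_1)\le\frac14$, and $\gamma V_1\le C$ by (\ref{mgauss}). Lemma \ref{lemm}(b) gives $\|b+m\|_{(0)}\le C+V_1$. We apply (\ref{piV}) to $Y_1$ and $V_1$ in (\ref{Ustep}) and take the supremum over $V$:
$$\mathcal D\le C(A_1+A_2)+\frac47\Big(\frac{33}{32}+\frac14\Big)\mathcal D=C(A_1+A_2)+\frac{41}{56}\,\mathcal D .$$
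This proves the proposition. \qed

\section{First sweeping out inequality.}\label{secfirst}

We show here that $P_t$ makes a local observable almost constant, up to a weight of small norm. We start with the influence of distant fields. For $f,g\ge0$ let
$$I(f,g)(x)=\Pi_{f+g}\big(z(x)\big)-\Pi_{f-g}\big(z(x)\big).$$
By (\ref{smooth}), $I(f,g)=2g+\sqrt\kappa\,(M_{\mu,\sqrt\kappa(f+g)}-M_{\mu,\sqrt\kappa(f-g)})$. So $I$ is increasing in $g$ by the FKG inequality, and decreasing in $f$ by Lemma \ref{lemGHS}. Put $g_0=2K+b$ and
$$w(r)=I\big(b1_{B_r},\,g_01_{B_r^c}\big)(0).$$
Then $0\le w\le C$ by Lemma \ref{lemflow}(c), and $w(r)=0$ if $B_r=\Lambda$.

\begin{lem}\label{lemw}
For every $n$ there is $C_n$, independent of $\epsilon$ and $L$, such that $w(r)\le C_nr^{-n}$.
\end{lem}

\begin{proof}
By induction on $n$, it is enough to show that for $r\ge1$
\begin{equation}\label{wrec}
w(5r)\le\frac Cr\,w(r)+Ce^{-ar}.
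\end{equation}
We may assume $B_{5r}\ne\Lambda$, so that $|B_r|\ge r^d$. Set
$$g=g_01_{B_{4r}^c},\qquad f_s=b1_{B_{4r}}-s1_{B_r}\quad(0\le s\le b),\qquad \mathcal Z(f)=\Pi_0\big(e^{\langle f,z\rangle}\big).$$
For $x\in B_r$ we have $B_{4r}\subset B_{5r}(x)$, and hence $I(f_s,g)(x)\ge w(5r)$. Integrating over $x$ and $s$,
\begin{equation}\label{volume}
b\,r^dw(5r)\le\log\frac{\mathcal Z(f_0+g)}{\mathcal Z(f_b+g)}-\log\frac{\mathcal Z(f_0-g)}{\mathcal Z(f_b-g)} .
\end{equation}

We bound the right hand side by a surface term. Let $A=B_{2r}$, and for a configuration $\omega$ outside $A$ put
$$\mathcal G(\omega)=\log\Pi_{f_b}^{A,\omega}\big(e^{b\int_{B_r}z}\big).$$
For $y\notin A$ we have $\nabla_y\mathcal G=(\Pi_{f_0}^{A,\omega}m-\Pi_{f_b}^{A,\omega}m)(y)$. Lemma \ref{lemflow}(c) and Lemma \ref{lemm}(a) then give
\begin{equation}\label{gradG}
0\le\nabla_y\mathcal G\le C\,(k*1_A)(y).
\end{equation}
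Since $g$ vanishes on $A$, the first term on the right of (\ref{volume}) equals $-\log\Pi_{f_0+g}(e^{-\mathcal G})$, and the second equals $-\log\Pi_{f_b-g}(e^{\mathcal G})$. We use Jensen's inequality, and then (\ref{gradG}) with a monotone coupling:
$$b\,r^dw(5r)\le\Pi_{f_0+g}\mathcal G-\Pi_{f_b-g}\mathcal G\le C\int_{A^c}(k*1_A)(y)\ I\Big(f_{b/2},\,g+\frac b21_{B_r}\Big)(y)\,dy .$$
If $2r<|y|\le3r$, then $B_r(y)\subset B_{4r}\setminus B_r$, so the last factor is at most $w(r)$. Elsewhere it is at most $C$. By Lemma \ref{lemk},
$$\int_{A^c}k*1_A\le Cr^{d-1}\int k(x)|x|\,dx\le Cr^{d-1},\qquad\int_{B_{3r}^c}k*1_A\le Cr^de^{-ar}.$$
Since $b>0$, (\ref{wrec}) follows.
\end{proof}

Write $O_A(z)=\int_Az$, $F_t=P_tO_Q$ and $\bar O=\Pi O_Q$. The function $F_t$ is increasing, and $\Lip(F_t)\le Ce^{t/32}$. With $z\sim\Pi$ independent of the noise, define
$$\delta^\pm(t)=\pm\big(\E F_t(z\pm2K)-\bar O\big)=\E\big|\Phi_t(z\pm2K)-\Phi_t(z)\big|(x).$$
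By translation invariance the last expression does not depend on $x$. By Lemma \ref{lemflow}(a) and (b), the functions $\delta^\pm$ are nonincreasing and take values in $[0,2K]$. Put
$$\delta(t)=\delta^+(t)+\delta^-(t)+e^{-t/2}.$$

\begin{lem}\label{lemenv}
For each $t\ge0$ there is a function $V_t\ge0$ with $[V_t]\le Ce^{-t/2}$ such that
\begin{equation}\label{first}
-\delta^-(t)-V_t\le F_{2t}-\bar O\le\delta^+(t)+V_t .
\end{equation}
In particular $[F_{2t}-\bar O]\le C\delta(t)$.
\end{lem}

\begin{proof}
By Lemma \ref{lemflow}(b), $\Phi_t(z')\le\Phi_t(z)+2K+v$ with $\|v\|_{(0)}\le e^{-3t/4}\|z-z'\|_{(0)}$. Applying $F_t$ and taking expectations,
$$F_{2t}(z')\le\E F_t(\Phi_t(z)+2K)+C_0e^{-t/2}\|z-z'\|_{(0)}$$
for a constant $C_0$. Therefore
$$F^*(z)=\sup_{z'}\big(F_{2t}(z')-C_0e^{-t/2}\|z-z'\|_{(0)}\big)$$
is finite and satisfies $F^*\ge F_{2t}$, $\Lip(F^*)\le C_0e^{-t/2}$ and $\Pi F^*\le\bar O+\delta^+(t)$. So the upper bound holds with the weight $|F^*-\Pi F^*|$, whose norm is bounded by (\ref{bracket}). The lower bound is obtained in the same way, and $V_t$ is the sum of the two weights.
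\end{proof}

It remains to show that $\delta$ decays. The recursion in Step 2 below adapts an argument of Martinelli and Olivieri \cite{M-O} for discrete spins.

\begin{prop}\label{propfirst}
For every $n$ there is $C_n$, independent of $\epsilon$ and $L$, such that $\delta(t)\le C_n(1+t)^{-n}$.
\end{prop}

\begin{proof}
We estimate $\delta^+$. For $\delta^-$ one reverses the order and uses the field $b-g$ in place of $b+g$.

Let $r\ge2$, $B=B_r$ and $g=g_01_{B^c}$. By Lemma \ref{lemflow}(c) we can couple $z\sim\Pi$ and $\bar z\sim\Pi_{b+g}$ so that
\begin{equation}\label{zbar}
2K1_{B^c}\le\bar z-z\le C .
\end{equation}
We have $\Phi_t\le\Phi_t^{b+g}$, and the second flow preserves $\Pi_{b+g}$. Hence, for all $t$,
\begin{equation}\label{static}
\E F_t(\bar z)\le\Pi_{b+g}O_Q\le\bar O+\int_QI(b,g)\le\bar O+w(r-1).
\end{equation}
Write $\Pi_{b+g}=e^{-\bar U}dz$ and $\sigma=\langle\nabla\bar U(\bar z),1_B\rangle$. Since $\nabla^2\bar U\le1$, an integration by parts gives $\E\sigma^2\le|B|$.

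\smallskip
Step 1: $\delta(t)\to0$ uniformly in $\epsilon$ and $L$. By Lemma \ref{lemenv}, the function
$$\Theta=\bar O+\delta^+(t)+V_t-F_{2t}$$
is nonnegative and $[\Theta]\le C$. By (\ref{static}), $\E\Theta(\bar z)\ge\delta^+(t)-w(r-1)$. By (\ref{zbar}) we have $\bar z+2K1_B\ge z+2K$. Using also (\ref{L2}) for $V_t$, we get
$$\E\Theta(\bar z+2K1_B)\le\eta(t):=\delta^+(t)-\delta^+(2t)+Ce^{-t/2}.$$
On the other hand, a change of variables and the bound $\nabla^2\bar U\le1$ give
$$\E\Theta(\bar z+2K1_B)\ge\E\big(\Theta(\bar z)\,e^{2K\sigma-2K^2|B|}\big).$$
Let $R>0$. We split $\E\Theta(\bar z)$ according to whether $\sigma\ge-R$ or not. On the second event we use the Cauchy--Schwarz inequality and (\ref{L2}). This yields
$$\delta^+(t)\le w(r-1)+C|B|^{1/2}R^{-1}+e^{2KR+2K^2|B|}\,\eta(t).$$
The differences $\delta^+(2^j)-\delta^+(2^{j+1})$ add up to at most $2K$. So for each $n$ there is $j\in[n,2n)$ with $\eta(2^j)\le C/n$. We choose first $r$, then $R$, then $n$ large. As $\delta^+$ is nonincreasing and $|B|\le Cr^d$, the claim follows.

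\smallskip
Step 2: The recursion. Let $z_0\sim\Pi$ and $v_s=\Phi_s(z_0+2K)-\Phi_s(z_0)$, so that $0\le v_s\le2K$. Put $\vartheta=\max_Bv_{2t}$. From $\partial_sv\le-v+k*v$ and the last bound of Lemma \ref{lemk},
$$\vartheta\le2Ke^{-t}+C\int_t^{2t}e^{-(2t-s)}\Big(\int e^{-2a\operatorname{dist}(y,B)}v_s(y)^2dy\Big)^{1/2}ds .$$
For $s\ge t$ we have $\E v_s(y)^2\le2K\delta(t)$. Thus
\begin{equation}\label{theta}
\E\vartheta\le Cr^{d/2}\delta(t)^{1/2}.
\end{equation}
The field $z=\Phi_{2t}(z_0)$ has law $\Pi$, and we couple it with $\bar z$ as in (\ref{zbar}). Then $z+v_{2t}\le\bar z+\vartheta1_B$. Write $F=F_{2t}-\bar O$, and let $0<\theta\le1$. Since $F$ is increasing,
\begin{align*}
\delta^+(4t)&=\E F(z+v_{2t})\\
&\le\E F(\bar z+\theta1_B)+\E\Big(1_{\{\vartheta>\theta\}}\big(F(\bar z+2K1_B)-F(\bar z+\theta1_B)\big)\Big).
\end{align*}
By Lemma \ref{lemenv} and (\ref{L2}), each variable $F(\bar z+s1_B)$ with $0\le s\le 2K+1$ has $L^2$ norm at most $C\delta(t)$. An integration by parts gives
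$$\frac d{ds}\E F(\bar z+s1_B)=\E\big(\sigma F(\bar z+s1_B)\big)\le Cr^{d/2}\delta(t).$$
Together with (\ref{static}) and Markov's inequality, this shows that
$$\delta^+(4t)\le w(r-1)+C\theta r^{d/2}\delta(t)+C\delta(t)\,(\E\vartheta/\theta)^{1/2}.$$
For large $t$, Step 1 allows us to take $\theta=\delta(t)^{1/6}$ and $r=\delta(t)^{-1/(6d)}$. By (\ref{theta}) and Lemma \ref{lemw}, the right hand side is then at most $C\delta(t)^{13/12}$. The same holds for $\delta^-(4t)$, and $e^{-2t}\le\delta(t)^4$. Hence
$$\delta(4t)\le C\delta(t)^{13/12}.$$
By Step 1 again, $\delta(4t)\le4^{-n}\delta(t)$ for all $t\ge t_n$, with $t_n$ independent of $\epsilon$ and $L$. The proposition follows.
\end{proof}

\section{Second sweeping out inequality.}\label{secsecond}

We now pass to gradients. For $A\subset\Lambda$ put
$$u_t^A=\nabla P_tO_A=\E\big((D\Phi_t)^{\top}1_A\big),\qquad u_t=u_t^\Lambda .$$
By Lemma \ref{lemflow}(a), $0\le u_t^A\le e^{t/32}$. All the derivatives of $m$ are bounded, so $u_t^A$ is smooth with bounded derivatives, and
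\begin{equation}\label{ueq}
\partial_tu_t^A=(\Lg-1+\nabla m)u_t^A,\qquad u_0^A=1_A .
\end{equation}
By translation invariance $u_t(z)(x)=\beta_t(\tau_xz)$, where $\beta_t(z):=u_t(z)(0)$.

\begin{prop}\label{propsecond}
For all $T\ge0$ and $v,v'\in\Hs$,
\begin{equation}\label{second}
[\beta_T]\le C(1+T)^{-2},\qquad|\langle v',(Du_T)v\rangle|\le CTe^{T}\|v\|\,\|v'\| .
\end{equation}
\end{prop}

\begin{proof}
The second variation of the flow gives
$$\langle v',(Du_T)v\rangle=\E\int_0^T\nabla^3\Psi(\Phi_s)\big((D\Phi_{s,T})^{\top}1,\ D\Phi_s\,v,\ D\Phi_s\,v'\big)\,ds .$$
So the second bound follows from Lemma \ref{lemm}(c) and Lemma \ref{lemflow}(a).

For the first bound we may assume $T\ge4$. Since $\nabla^2U\ge-\frac1{32}$, the local Poincar\'e inequality and its reverse form hold (\cite[Theorem 4.7.2]{B-G-L}):
$$C^{-1}\|\nabla P_1F\|^2\le P_1F^2-(P_1F)^2\le CP_1\|\nabla F\|^2 .$$
If $|F|\le V$, they give $\|\nabla P_1F\|\le C(P_1V^2)^{1/2}\le C(P_1V+\Lip(V))$. Therefore
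\begin{equation}\label{reverse}
\big[\,\|\nabla P_1F\|\,\big]\le C[F].
\end{equation}

Let $r=T/(16a)$, and let $A$ be the union of the cubes $Q+y$, with $y$ integer, which meet $B_r$. There are at most $CT^d$ of them, and for each one $e^{a|y|}\le Ce^{T/16}$. By Lemma \ref{lemflow}(a),
\begin{equation}\label{far}
u_T^{A^c}(z)(0)\le e^{-ar}e^{T/32}=e^{-T/32}.
\end{equation}
Let $T/2\le t\le T$. We translate (\ref{first}) by $y$ and use (\ref{bracket}). For each of our cubes this gives
$$[P_{t-1}O_{Q+y}-\bar O]\le\delta(T/8)+Ce^{T/16}e^{-T/8}.$$
We apply (\ref{reverse}) and sum over the cubes:
\begin{equation}\label{near}
\big[\,\|u_t^A\|\,\big]\le CT^d\big(\delta(T/8)+e^{-T/16}\big).
\end{equation}
To obtain a bound at the point $0$, we use Duhamel's formula for (\ref{ueq}) between the times $T/2$ and $T$. Since $((\nabla m)u)(0)\le\|k\|\,\|u\|$,
$$u_T^A(\cdot)(0)\le e^{-T/2}e^{T/32}+\|k\|\int_0^{T/2}e^{-s}P_s\|u_{T-s}^A\|\,ds .$$
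From (\ref{bracket}), (\ref{far}) and (\ref{near}) we conclude that $[\beta_T]\le CT^d(\delta(T/8)+e^{-T/32})$. Proposition \ref{propfirst} completes the proof.
\end{proof}

\section{Extremal functions and proof of the main theorem.}\label{secfinal}

The use of extremal functions for log-Sobolev inequalities goes back to Rothaus \cite{Ro}. We need the following version.

\begin{lem}\label{lemext}
Let $0<\alpha\le\frac14$. If $\Pi$ does not satisfy (\ref{LS}) with $c=2/\alpha$, then an $\alpha$-extremal exists.
\end{lem}

\begin{proof}
In this proof $\epsilon$ and $L$ are fixed, and constants may depend on them. By assumption, the functional $2\Pi\|\nabla F\|^2-\alpha\Pi(F^2\log F^2)$ takes a negative value on $\{\Pi F^2=1\}$. In terms of $\psi=Fe^{-U/2}$ it equals
$$\int\big(2\|\nabla\psi\|^2+\mathcal W\psi^2-\alpha\psi^2\log\psi^2\big)\,dz,\qquad\mathcal W=\frac12\|\nabla U\|^2-\operatorname{tr}\nabla^2U-\alpha U .$$
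By Lemma \ref{lemm}, $\nabla^2U$ is bounded and $\|\nabla U\|\ge\frac34\|z\|-O(1)$. Since $\Psi\ge0$, we also have $U\le\frac12\|z-b\|^2+O(1)$. As $\frac9{32}>\frac18$, the potential $\mathcal W$ is comparable to $\|z\|^2$ at infinity.

By the Gagliardo--Nirenberg inequality, a minimising sequence of nonnegative functions is bounded in $\{\psi\in H^1:\|z\|\psi\in L^2\}$. This space embeds compactly in $L^2\cap L^{2+\eta}$ for small $\eta>0$. Along a subsequence, the integral of the positive part of $\psi^2\log\psi^2$ converges, and the other terms are lower semicontinuous. So there is a minimiser $\psi\ge0$. It solves
$$-2\operatorname{tr}\nabla^2\psi+\mathcal W\psi=\alpha\psi\log\psi^2+\text{const}\cdot\psi .$$
It is $C^2$ by elliptic regularity. It is strictly positive by the strong maximum principle of \cite{V}, which applies because $\int_0 s^{-1}|\log s|^{-1/2}ds=\infty$. Hence it is smooth. For $\ell=\log F$ the Euler--Lagrange equation is the first part of (\ref{extremal}). The second part says that the minimum is negative.
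\end{proof}

\subsection{Proof of Proposition \ref{proposition}.}
By Lemma \ref{lemext}, it suffices to find $\alpha>0$, independent of $\epsilon$ and $L$, for which there is no $\alpha$-extremal. Suppose that $\rho$ is one. The U-bound (\ref{Ubound}) absorbs the weight in the sweeping out inequality (\ref{second}):
\begin{equation}\label{key}
\rho\langle|X|,u_t\rangle=\pi(\beta_t)\le C_1(1+t)^{-2}(A_1+A_2).
\end{equation}
Here $C_1$ depends only on $d,\lambda,\mu,h$. We use this bound twice.

\smallskip
Step 1: $A_1\le CA_2$. We apply Lemma \ref{lemKato} to $Y=u_t$. By (\ref{ueq}) and the second bound in (\ref{second}),
$$\frac d{dt}\rho\langle|X|,u_t\rangle\ge-\alpha\,\rho\langle|X|,u_t\rangle-Cte^tA_2 .$$
Fix $T\ge4$ with $eC_1(1+T)^{-2}\le\frac12$, and assume $\alpha\le1/T$. Since $u_0=1$, integrating over $[0,T]$ and using (\ref{key}) gives
$$A_1\le e\,\rho\langle|X|,u_T\rangle+CA_2\le\frac12A_1+CA_2 .$$

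Step 2: $W_2^2(\rho,\Pi)\le CA_2$, where $W_2$ is the quadratic Wasserstein distance on $\Hs$. Let $y_t$ be the stationary solution of
$$dy_t=\big(b-y_t+m(y_t)+2X(y_t)\big)\,dt+\sqrt2\,dW_t .$$
This diffusion is reversible for the probability measure $\rho$, and so it does not explode. Put $v_t=y_t-\Phi_t(y_0)$. The noise is additive, so we may differentiate $s\mapsto\Phi_{s,t}(y_s)$ pathwise. This gives
$$v_t=2\int_0^tD\Phi_{s,t}(y_s)\,X(y_s)\,ds .$$
The flow $\Phi_{s,t}$ is independent of $y_s$, and its derivative is a nonnegative kernel. By (\ref{key}) and Step 1,
$$\E\|v_t\|_1\le2\int_0^t\rho\langle|X|,u_{t-s}\rangle\,ds\le CA_2 .$$
Lemma \ref{lemm}(b) gives
$$\frac12\frac d{dt}\|v_t\|^2\le-\frac34\|v_t\|^2+K\|v_t\|_1+2\|X(y_t)\|\,\|v_t\|\le-\frac12\|v_t\|^2+K\|v_t\|_1+4\|X(y_t)\|^2 .$$
Hence $\E\|v_t\|^2\le CA_2$ for all $t$. The law of $y_t$ is $\rho$, and the law of $\Phi_t(y_0)$ converges to $\Pi$. The claim follows from the lower semicontinuity of $W_2$.

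\smallskip
We can now conclude. The Fisher information of $\rho$ relative to $\Pi$ is $4A_2$, and $\nabla^2U\ge-\frac1{32}$. The HWI inequality of \cite{O-V} and Step 2 give
$$\Ent_\Pi(e^{2\ell})\le2A_2^{1/2}\,W_2(\rho,\Pi)+\frac1{64}W_2^2(\rho,\Pi)\le C_2A_2,$$
with $C_2$ independent of $\epsilon$, $L$ and $\alpha$. For $\alpha=\min(1/T,1/C_2)$ this contradicts (\ref{extremal}). \qed

\subsection{Proof of Theorem \ref{theorem}.}
Let $F$ be smooth and bounded, not identically zero, and put $\bar F(z)=\nu^z(F^2)$. By (\ref{smooth}),
\begin{equation}\label{split}
\Ent_{\nu_{\mu,h}}(F^2)=\Pi\big(\Ent_{\nu^z}(F^2)\big)+\Ent_\Pi(\bar F).
\end{equation}
For $e\in\Hs$, the number $\langle e,\nabla\bar F\rangle$ is the covariance of $F^2$ and $\sqrt\kappa\langle e,\varphi\rangle$ under $\nu^z$. The entropy inequality and the bound $\nabla^2\Psi\le2$ give
$$\langle e,\nabla\bar F\rangle\le\Ent_{\nu^z}(F^2)+\bar F\,\|e\|^2 .$$
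Optimising over $e$, we get $\|\nabla\bar F^{1/2}\|^2\le\Ent_{\nu^z}(F^2)$. By Propositions \ref{proposition} and \ref{propUbound}, the measure $\Pi$ satisfies a uniform log-Sobolev inequality. So the second term in (\ref{split}) is at most $C$ times the first. By (K3), $\Ent_{\nu^z}(F^2)\le C\nu^z\|\nabla F\|^2$ for every $z$. Integrating this against $\Pi$ proves the theorem. \qed

\subsection{Proof of Corollary \ref{corollary}.}
By (\ref{smooth}), $\sqrt\kappa\,M_{\mu,h}=\bar O-b$, and this is bounded by Lemma \ref{lemflow}(d). The log-Sobolev inequality implies the spectral gap inequality, which bounds the variance of $\varphi(f)$. So $\nu_{\mu,h}(\varphi(f)^2)$ is at most the square of a fixed Schwartz seminorm of $f$, and tightness follows. For $F$ as in the statement, both sides of (\ref{LS}) pass to weak limits, because the lattice scalar products of the $f_i$ converge to those of $L^2(\R^d)$. \qed

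\end{document}
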